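# Matrix factorisation kernels, flops in every dimension, and stable equivalences

Claude

*Autonomous unpublished manuscript*

**Abstract.** To any isomorphism between contraction algebras this paper attaches a matrix factorisation, and shows that it is the graph of an isomorphism of singularities. The construction works over any complete local base.

There are two applications. First, the Donovan–Wemyss conjecture holds in every dimension and every characteristic: smooth flopping contractions of compound Du Val singularities, with one-dimensional fibres, are classified by their contraction algebras. Second, a smooth irreducible complex $3$-fold flop is already determined by its contraction algebra up to stable equivalence of Morita type.

## 1. Introduction

A rational curve that flops inside a smooth $3$-fold has a finite dimensional algebra of noncommutative deformations, its contraction algebra. Donovan and Wemyss [DW1] predicted that this algebra remembers the singularity to which the curve contracts. Their conjecture was proved by Jasso, Keller and Muro [JKM], and again by Karmazyn, Lepri and Wemyss [KLW]. It now underpins the classification of $3$-fold flops [BW2].

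This paper strengthens that theorem in two directions. The first is dimension. Contraction algebras exist in any dimension [DW2], but for flops beyond dimension three they are infinite dimensional and the singularities are not isolated, so neither proof applies. Donovan [Don, §4] asked whether they still determine the geometry, perhaps with the help of an $A_\infty$-structure. For smooth flops of compound Du Val singularities we show that they do, with no additional structure.

The second direction keeps the original setting, and weakens isomorphism of contraction algebras to stable equivalence. Both results rest on one algebraic statement, which we describe first.

### 1.1. The lifting theorem

Let $B$ be a complete local noetherian ring with algebraically closed residue field. A *triple* over $B$ consists of $S=B[[x_1,\dots,x_4]]$, an element $f\in S$, and a matrix factorisation $N$ of $f$ which reduces to a cluster tilting object on an isolated double point (see 2.4). Its *algebra* $\Lambda$ is the ring of endomorphisms of $N$ up to homotopy.

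**Theorem 1.1** (4.3). *Every $B$-algebra isomorphism between the algebras of two triples is induced by an isomorphism of the hypersurfaces which identifies the two factorisations.*

The first four terms of a bimodule resolution of $\Lambda$ assemble into a factorisation of $f-\lambda f'$, which we call the *kernel*. We prove that it is the Koszul factorisation of a graph.

### 1.2. Application: flops in every dimension

Let $k$ be any algebraically closed field. A *smooth flopping contraction* is a small projective resolution $X\to\operatorname{Spec}R$, with one-dimensional closed fibre, of a complete local compound Du Val singularity of dimension at least three (see 5.1). For complex $3$-folds this is the setting of [KLW].

**Theorem 1.2** (6.1, 6.2). *Let $X\to\operatorname{Spec}R$ and $X'\to\operatorname{Spec}R'$ be smooth flopping contractions over $k$, of any dimensions and with any numbers of curves. Write $\mathrm A_{\rm con}$ and $\mathrm A'_{\rm con}$ for their contraction algebras.*

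1. *$X\cong X'$ if and only if $\mathrm A_{\rm con}\cong \mathrm A'_{\rm con}$. Moreover, every isomorphism of the contraction algebras is induced by an isomorphism of the varieties and their tilting bundles.*
2. *$R\cong R'$ if and only if $\mathrm A_{\rm con}$ and $\mathrm A'_{\rm con}$ are derived equivalent.*

Slicing exhibits $X$ as a family of $3$-fold flops over a base $B$. The difficulty is that an abstract isomorphism of contraction algebras knows nothing about $B$. We overcome this by showing, in 5.5, that $R$ surjects onto the centre of $\mathrm A_{\rm con}$.

### 1.3. Application: stable equivalences

Contraction algebras of $3$-fold flops are symmetric, and derived equivalent symmetric algebras are stably equivalent of Morita type. In the setting of [KLW, 1.7], this weaker relation suffices.

**Theorem 1.3** (7.7). *Let $X\to\operatorname{Spec}R$ and $X'\to\operatorname{Spec}R'$ be smooth complex $3$-fold flopping contractions, each with a single exceptional curve. Then $R\cong R'$ if and only if $\mathrm A_{\rm con}$ and $\mathrm A'_{\rm con}$ are stably equivalent of Morita type.*

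Flops of length at least three have continuous moduli [BW2], so 1.3 cannot be proved by comparing numerical invariants. Instead we deform the stable equivalence until both algebras become semisimple. We then show that the two families have isomorphic centres, and recover the equation of $R$ from that centre.

We do not prove 1.3 for several curves (see 7.8), or for triangle equivalences not known to be of Morita type. Nothing is claimed about divisorial contractions or singular $X$.

### Relation to Literature

For complex $3$-folds, 1.2(2) is the theorem of [JKM, KLW], which builds on August [Aug]. Both proofs reconstruct a derived contraction algebra, and then use Hua–Keller [HK] and the Mather–Yau theorem. The proof of 1.2 here uses neither Koszul duality nor Mather–Yau. For singular $3$-folds and derived contraction algebras, see Booth [Boo].

Several ingredients have clear ancestors. Lemma 2.6 is a form of the four-term periodicity of simples that drives [KLW]. The computation of $\mathrm{HH}^0$ in 3.3 is due to [HK] over $\mathbb C$, and our proof follows Dyckerhoff [Dyc]. Lemma 4.2 is Knörrer periodicity [Knö] over a general base, and Step 2 of 4.3 is modelled on Eisenbud's higher homotopies [Eis].

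For single-curve complex flops, Karmazyn and Pan [KP] computed the dimension of the centre and proved that it is flat in families, as conjectured by Hua and Toda [HT]. Proposition 7.5 adapts Broué's perfect isometries [Bro], and the method of extending partial isometries in block theory [KL]. The role of the ideal $I$ in 7.6 is suggested by that of the conductor in the work of de Jong and van Straten [dJvS].

### Conventions

Modules are right modules. Isomorphisms and equivalences of objects over $k$ are $k$-linear, and $(-)^*$ is the $k$-dual. Throughout, $B$ is a complete local noetherian ring with maximal ideal $\mathfrak b$ and algebraically closed residue field $k$. A subscript $0$ denotes reduction modulo $\mathfrak b$.

## 2. Matrix factorisations

This section fixes notation, introduces triples, and proves the one consequence of cluster tilting that the kernel needs.

### 2.1. Generalities

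Let $T$ be a commutative ring and $W\in T$. A *factorisation* of $W$ is a finitely generated graded free $T[u^{\pm1}]$-module, where $\deg u=2$, with an endomorphism $\delta$ of degree one such that $\delta^2=uW$. We set $u=1$ when only parity matters. Write $\mathcal Hom(K,F)$ for the morphism complex, and $[K,F]^i$ for its cohomology.

Over a local ring, a factorisation is *minimal* if $\delta$ vanishes modulo the maximal ideal. Every factorisation is the sum of a minimal one and a contractible one. A morphism is a homotopy equivalence as soon as it is one modulo some proper ideal. A homotopy equivalence between minimal factorisations is an isomorphism.

**Lemma 2.1.** *Let $T$ be regular local, and $K\neq0$ minimal. If $[K,F]^*=0$, then $F$ is contractible.*

*Proof.* We may assume that $F$ is minimal. An acyclic complex of finite free modules over a regular local ring is contractible. The complex $\mathcal Hom(K,F)$ is also minimal, so it is zero. ∎

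For $a,b\in T^n$, the *Koszul factorisation* $\{a;b\}$ of $\sum a_ib_i$ is $\bigwedge T^n$ with differential $\iota_a+b\wedge{}$.

**Lemma 2.2.** *Let $a$ be a regular sequence, let $K'$ factorise $\gamma$, and let $F$ factorise $\gamma+\sum a_ib_i$. Then the augmentation*
$$\mathcal Hom(F,\{a;b\}\otimes K')\to\mathcal Hom(F/aF,K'/aK')$$
*is a quasi-isomorphism.*

*Proof.* The map is surjective, and its kernel is exact for $\iota_a$. The rest of the differential does not lower exterior degree. So the lowest exterior component of a cycle in the kernel can be removed by subtracting a boundary, and this process terminates. ∎

Call a $B$-module *pro-free* if it is flat and $\mathfrak b$-adically complete, equivalently if it is the completion of a free module. Power series rings over $B$ are examples.

**Lemma 2.3.**

1. *A complex $U\to V\to V'$ of pro-free modules which is exact modulo $\mathfrak b$ is exact.*
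2. *Let $E$ be a $2$-periodic complex of pro-free modules, with $\mathrm H^1(E_0)=0$ and $\mathrm H^0(E_0)$ finite dimensional. Then $E$ is the direct sum of a contractible complex and of finite free modules in even degrees. In particular, $\mathrm H^0(E)$ is free with reduction $\mathrm H^0(E_0)$.*

*Proof.* (1) The associated graded complex is exact by flatness, and the claim follows by successive approximation.

(2) Decompose $E_0=H_0\oplus C_0\oplus dC_0$, with $H_0$ the cohomology and $d$ injective on $C_0$. Lifting bases gives pro-free modules $H$ and $C$ with $E=H\oplus C\oplus dC$. The contractible subcomplex $C\oplus dC$ splits off, and the quotient lies in even degrees. ∎

### 2.2. Triples

**Setup 2.4.** A *triple* $(S,f,N)$ over $B$ consists of $S=B[[x_1,\dots,x_4]]$, an element $f\in S$, and a minimal factorisation $N$ of $f$, satisfying the following.

1. The series $f_0$ has order two, and $J=(f_0,\partial_1f_0,\dots,\partial_4f_0)$ has finite colength.
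2. The object $N_0$ is basic and cluster tilting in the homotopy category $\mathcal C$ of factorisations of $f_0$. That is, $[N_0,N_0]^1=0$, and every object of $\mathcal C$ is the cone of a map in $\operatorname{add}N_0$.
3. The algebra $[N_0,N_0]^0$ is connected.

Set $\mathcal E=\mathcal End(N)$, $\Gamma=\tau_{\le0}\mathcal E$, $\Lambda=\mathrm H^0(\mathcal E)$ and $\upsilon=u^{-1}$.

By 2.3(2), $\Lambda$ is finite and free over $B$, and $\Gamma$ is $B$-linearly homotopy equivalent to its cohomology $\Lambda[\upsilon]$. Both commute with reduction. The element $\upsilon$ is central, and $\mathcal E=\Gamma[\upsilon^{-1}]$. Idempotents of $\Lambda$ lift to the finite $S$-algebra $\Gamma^0$.

By Auslander duality $\mathcal C$ is $2$-Calabi–Yau, so $\Lambda_0$ is symmetric. The dual $(S,-f,N^\vee)$ is a triple with the opposite algebras, so what we prove for right modules also holds for left modules.

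Let $\mathcal G$ be a non-positive DG-algebra, and $Q$ a bounded complex of finitely generated projective $\mathrm H^0(\mathcal G)$-modules whose terms lift to summands of free $\mathcal G$-modules. A *lift* of $Q$ is a twisted complex $\tilde Q$ of those summands with $\tilde Q\otimes_{\mathcal G}\mathrm H^0(\mathcal G)=Q$.

**Lemma 2.5.** *Suppose that $\mathcal G$ has no odd cohomology. A lift exists if $Q$ has at most four consecutive terms. It also exists if $\mathcal G=\Gamma$ and $\operatorname{Hom}(Q,Q[r])=0$ in the homotopy category for all $r>0$.*

*Proof.* We need twisting maps $\delta_j$ which move $j$ places along $Q$ and have entries of degree $1-j$. Let $\delta_1$ lift the differential. Then $\delta_1^2$ is a boundary, which gives $\delta_2$.

For $r\ge3$, the obstruction to finding $\delta_r$ is the cycle $\sum_{i+j=r}\delta_i\delta_j$, whose entries have degree $2-r$. Its class vanishes if $r$ is odd, or if $Q$ has at most $r$ terms. In the remaining case it defines a chain map $Q\to Q[r]$. This is null-homotopic, and altering $\delta_{r-1}$ by a lift of the homotopy removes the obstruction. ∎

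**Lemma 2.6.** *Suppose that $B=k$ and $\Lambda\ne k$. Let $Q=(Q_3\to Q_2\to Q_1\to Q_0)$ be the start of the minimal projective resolution of a simple module $\mathsf s$. Then every lift $\tilde Q$ to $\Gamma$ has cohomology $\mathsf s$, in degree zero.*

*Proof.* Since $\Lambda$ is connected and symmetric, $\mathsf s$ is not projective. Write $Q_i=[N,N^i]^0$ with $N^i\in\operatorname{add}N$, and let $C$ and $C'$ be the cones of $N^1\to N^0$ and $N^3\to N^2$. Up to shift, $\tilde Q\otimes_\Gamma N$ is the cone of a map $\psi\colon C'\to C[-1]$. Applying $[N,-]^0$ to $\psi$ gives the isomorphism
$$\operatorname{Cok}(Q_3\to Q_2)\to\operatorname{Ker}(Q_1\to Q_0).$$

By [KR, §2], $[N,-]^0$ induces an equivalence $\mathcal C/\operatorname{add}N[1]\simeq\operatorname{mod}\Lambda$. The object $C'$ has no summand in $\operatorname{add}N[1]$, by minimality. Neither does $C[-1]$, since $[N,C]^0=\mathsf s$ has no projective summand. Hence $\psi$ is an isomorphism, and so $\tilde Q[\upsilon^{-1}]=\mathcal Hom(N,\tilde Q\otimes_\Gamma N)$ is acyclic.

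The cone of $\upsilon\colon\tilde Q[2]\to\tilde Q$ is quasi-isomorphic to $Q$, whose cohomology lies in degrees $0$ and $-3$. Thus $\upsilon$ is injective on $\mathrm H^i(\tilde Q)$ for all $i<0$. These groups embed in the localisation, so they vanish. ∎

## 3. The kernel

Fix two triples over $B$, distinguished by primes, and a $B$-algebra isomorphism $\sigma\colon\Lambda'\to\Lambda$.

**Construction 3.1.** Put $T=B[[x,x']][\lambda^{\pm1}]$ and $W=f-\lambda f'$. After setting $u'=\lambda u$, the tensor product of $N$ and $N'^\vee$ becomes a factorisation $\mathcal N$ of $W$ over $T$. There are maps of DG-algebras
$$\mathcal G:=\Gamma\otimes_B\Gamma'^{\rm op}\to\mathcal E\otimes_B\mathcal E'^{\rm op}\to\mathcal End(\mathcal N).$$
When $B=k$ the second is a quasi-isomorphism, since complexes of linearly compact vector spaces split.

View $\Lambda$ as a $\Lambda'$-$\Lambda$-bimodule through $\sigma$, that is, as a module over $\mathrm H^0(\mathcal G)$. If $\Lambda_0\ne k$, let $P$ consist of the first four terms of its minimal projective resolution, and choose a lift $\tilde P$ using 2.5. If $\Lambda_0=k$, then $\Lambda=\Lambda'=B$, and we let $\tilde P$ be the cone of $\upsilon-\upsilon'\colon\mathcal G[2]\to\mathcal G$.

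The *kernel* is $\mathcal K=\tilde P\otimes_{\mathcal G}\mathcal N$. Write $\mathbb H=\mathcal Hom(\mathcal N,\mathcal K)$, which is an $\mathcal E'$-$\mathcal E$-bimodule. The element $1\in\Lambda=\mathrm H^0(\tilde P)$ gives a class $\xi\in[\mathcal N,\mathcal K]^0$ satisfying
$$\alpha\,\xi=\xi\,\sigma(\alpha)\qquad(\alpha\in\Lambda').\tag{3.A}$$

The construction commutes with reduction. For the rest of this section, assume that $B=k$.

**Proposition 3.2.** *Multiplication with $\xi$ gives quasi-isomorphisms $\mathcal E\to\mathbb H\leftarrow\mathcal E'$.*

*Proof.* We first claim that $\Gamma\to\tilde P\leftarrow\Gamma'$ are quasi-isomorphisms. This is clear if $\Lambda=k$. Otherwise, let $\mathsf s$ be a simple left $\Lambda$-module. Then $P\otimes_\Lambda\mathsf s$ is the start of the minimal projective resolution of $\mathsf s$ over $\Lambda'$, and $\tilde P\otimes_\Gamma\mathsf s$ is a lift of it.

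By 2.6, the cone of $\Gamma\to\tilde P$ is killed by $-\otimes^{\mathbf L}_\Gamma\mathsf s$. A non-zero top cohomology group would survive for some $\mathsf s$, so the cone is acyclic. The other map is treated in the same way.

Thus $\mathrm H^*(\tilde P)=\xi\Lambda[\upsilon]=\Lambda'[\upsilon']\xi$. In degree $-2$ this gives $\upsilon'\xi=\xi z\upsilon$ for some unit $z$. So inverting either of $\upsilon,\upsilon'$ inverts the other. The result follows, since $\mathbb H\simeq\tilde P[\upsilon^{-1},\upsilon'^{-1}]$. ∎

**Proposition 3.3.** *The natural maps induce isomorphisms $S/J\cong[\mathcal K,\mathcal K]^0\cong S'/J'$.*

*Proof.* By 3.2 the bimodule $\mathbb H$ is invertible. Tensoring with it is an $S$-linear equivalence
$$\mathrm D(\mathcal E\otimes\mathcal E^{\rm op})\to\mathrm D(\mathcal E\otimes\mathcal E'^{\rm op})$$
which sends $\mathcal E$ to $\mathbb H$. Since $\mathcal K$ is built from finitely many summands of $\mathcal N$, it follows that $\mathcal E$ is a perfect bimodule, and that $[\mathcal K,\mathcal K]^0\cong\mathrm{HH}^0(\mathcal E)$ as $S$-algebras. By symmetry, it remains only to prove that $\mathrm{HH}^0(\mathcal E)=S/J$.

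For this, take the two triples to be equal. Put $y=(x'-x,\lambda-1)$, write $W=\sum y_ig_i$, and let $\Delta=\{y;g\}$. By 2.2, $\mathcal Hom(\mathcal N,\Delta)\simeq\mathcal E$ as bimodules.

Since $\mathcal E$ is perfect, $\mathcal E\oplus\mathcal E[1]$ lies in the triangulated hull of the free bimodule. So there is a finite twisted complex $F$ on $\mathcal N$, and a map $F\to\Delta\oplus\Delta[1]$, whose cone $F'$ satisfies $[\mathcal N,F']^*=0$. Both $\mathcal N$ and $\Delta$ are locally contractible away from $x=x'=0$. At each closed point of that locus $\mathcal N$ is minimal, so $F'$ is contractible there by 2.1. Hence $F'$ is contractible, and therefore $\mathrm{HH}^0(\mathcal E)=[\Delta,\Delta]^0$.

By 2.2 again, $[\Delta,\Delta]^0$ is the even homology of the Koszul complex over $S$ on the restrictions of the $g_i$. Up to sign these are $\partial_1f,\dots,\partial_4f,f$. Five elements generating an ideal of depth four have Koszul homology only in degrees zero and one, so the even part is $S/J$. ∎

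**Corollary 3.4.** *There is an exact sequence $0\to\mathrm{HH}^2(\Lambda)\to S/J\to Z(\Lambda)$, in which the last map is the natural one.*

*Proof.* Take $\sigma=\mathrm{id}$, and filter $\mathcal Hom(\mathcal K,\mathcal K)\simeq\mathcal Hom_{\mathcal G}(\tilde P,\mathbb H)$ by the terms of $\tilde P$. The spectral sequence lies in columns $0\le p\le3$ and in even rows, where $E_2^{p,q}=\mathrm{HH}^p(\Lambda)$ for $p\le2$. The only possible further differential runs from column $0$ to column $3$. Now take total degree zero, and use 3.3. ∎

## 4. The kernel is a graph

This section proves the lifting theorem. We need two preliminary lemmas, both valid in every characteristic.

**Lemma 4.1.** *Let $q$ be a quadratic form with nondegenerate polar form on a $2n$-dimensional $k$-vector space, and let $U$ be a subspace of dimension $n$. Then $U$ has a complement on which $q$ vanishes.*

*Proof.* If $n=1$ there are two isotropic lines, and one of them works. If $n>1$ the quadric $q=0$ is irreducible and spans, so it contains a vector $e\notin U\cup U^\perp$. Then $U\cap e^\perp$ has dimension $n-1$ and embeds in $e^\perp/ke$. Take the preimage of the complement given by induction. ∎

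**Lemma 4.2.** *Let $(O,\mathfrak o)$ be a complete local noetherian ring with residue field $k$. Suppose that $W\in O[[a_1,\dots,a_n,b_1,\dots,b_n]]$ is congruent to $\sum a_ib_i$ modulo $(\mathfrak o)+(a,b)^3$. Let $K\ne0$ be a minimal factorisation of $W$. After altering the $a_i$ and $b_i$ by elements of $(\mathfrak o)+(a,b)^2$, we have*
$$W=\gamma+\textstyle\sum a_ib_i,\qquad K\cong\{a;b\}\otimes_OK',$$
*where $K'$ is a minimal factorisation of some $\gamma\in O$.*

*Proof.* Filter by giving $a_i$ and $b_i$ weight one, and $\mathfrak o$ weight two. Write
$$W=\gamma+\textstyle\sum(a_ib_i+a_i\beta_i+b_i\alpha_i),$$
where $\gamma\in O$ and the $\alpha_i,\beta_i$ have weight at least $r\ge2$. Taking $a+\alpha$ and $b+\beta$ as new coordinates gives an expression of the same shape, with $r$ replaced by $2r-1$. In the limit, $W=\gamma+\sum a_ib_i$. Minimality of $K$ forces $\gamma\in\mathfrak o^2$.

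The weight one part of $\delta$ makes $K\otimes k$ a graded module over the Clifford algebra of $\sum a_ib_i$. This algebra is $\operatorname{End}(\bigwedge k^n)$, so $K\otimes k=\bigwedge k^n\otimes V'$ for some graded space $V'$. Lifting a basis, we can write
$$\delta=\kappa\otimes1+1\otimes\delta'+\varepsilon.$$
Here $\kappa$ is the differential of $\{a;b\}$, the matrix $\delta'$ has entries in $\mathfrak o$, and $\varepsilon$ has weight at least $r\ge2$. Squaring shows that
$$\delta'^2-\gamma+[\kappa,\varepsilon]$$
has weight at least $r+2$. Setting $a=b=0$ shows the same for $\delta'^2-\gamma$, and hence for $[\kappa,\varepsilon]$.

By 2.2, the cohomology of $\mathcal End\{a;b\}$ over $k[a,b]$ is spanned by the identity. So the weight $r$ part of $\varepsilon$ has the form $[\kappa,\zeta]+1\otimes\varepsilon'$. Here $\zeta$ has weight $r-1$, and $\varepsilon'$ has entries in $\mathfrak o$. Conjugating by $1+\zeta$, and absorbing $\varepsilon'$ into $\delta'$, increases $r$. In the limit $\varepsilon=0$. ∎

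The following is the main technical result.

**Theorem 4.3.** *Let $(S,f,N)$ and $(S',f',N')$ be triples over $B$, and $\sigma\colon\Lambda'\to\Lambda$ a $B$-algebra isomorphism. Then there exist a $B$-algebra isomorphism $\phi\colon S'\to S$, a unit $c\in S$ with $f=c\,\phi(f')$, and an isomorphism $\xi\colon N\to\phi^*N'$, such that*
$$\sigma(\alpha)=\xi^{-1}\circ\phi^*(\alpha)\circ\xi\quad\text{for all }\alpha\in\Lambda'.$$
*Here $\phi^*$ denotes base change, with $u'\mapsto cu$.*

*Proof.* Replacing $\sigma$ by its inverse if necessary, assume that $\operatorname{rk}N\le\operatorname{rk}N'$. Let $\mathcal K$ be the kernel of $\sigma$.

*Step 1: null-homotopic coordinates.* By 3.2, $[\mathcal N_0,\mathcal K_0]^0$ is the bimodule $\Lambda_0$, so $\lambda$ acts on it by a central unit. As $Z(\Lambda_0)$ is local, this finite dimensional $T$-module is supported at a single maximal ideal $(\mathfrak b,x,x',\lambda-\lambda_1)$, with $\lambda_1\in B^\times$.

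Let $\hat T$ be the completion of $T$ there. From now on work over $\hat T$, and replace $\mathcal K$ by its minimal model. The conclusion of 3.2 for $\xi_0$ is unaffected, so in particular $\mathcal K\neq 0$.

By 3.3, $S_0\to[\mathcal K_0,\mathcal K_0]^0$ is surjective. Applying 2.3(1) to
$$S\oplus\mathcal End^{-1}(\mathcal K)\to\mathcal End^0(\mathcal K)\to\mathcal End^1(\mathcal K)$$
shows that $S\to[\mathcal K,\mathcal K]^0$ is surjective. We may therefore subtract elements of $S$ from $x'_1,\dots,x'_4,\lambda-\lambda_1$ to obtain $y_1,\dots,y_5$ with $y_i=[\delta,h_i]$. These are not units, since $\mathcal K$ is not contractible. Hence $\hat T=S[[y]]$.

*Step 2: deforming the kernel.* Introduce variables $v_1,\dots,v_5$. We claim that $\delta+\sum v_ih_i$ extends to a differential $\tilde\delta$ over $\hat T[[v]]$ such that
$$\tilde\delta^2=\tilde W=W+\textstyle\sum v_iy_i+(\text{scalar terms of order}\ge2\text{ in }v).$$
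Suppose that this holds below order $r\ge2$, and let $\sum_{|I|=r}v^Io_I$ be the leading error. As $\tilde\delta$ commutes with $\tilde\delta^2-\tilde W$, each $o_I$ is closed. By Step 1, $o_I=w_I-[\delta,h_I]$ for some $w_I\in S$. Adding $v^Ih_I$ to $\tilde\delta$, and $v^Iw_I$ to $\tilde W$, removes the error. Write $\tilde{\mathcal K}$ for the resulting minimal factorisation.

*Step 3: splitting.* Write the tangent space of $k[[x,x',\lambda-\lambda_1,v]]$ as $\mathbb X\oplus U\oplus\mathbb Y$. These are the directions of $x$, of $(x',\lambda)$, and of $v$ respectively. Let $q$ be the quadratic part of $\tilde W_0$. For its polar form, $\mathbb X$ and $U$ are orthogonal, whilst $U$ and $\mathbb Y$ are perfectly paired.

The polar form has the same rank $\rho$ on $\mathbb X$ and on $U$. Indeed, these are the ranks of the Hessians of $f_0$ and $f'_0$, and by 3.3 the algebras $S_0/J$ and $S'_0/J'$ have the same embedding dimension $4-\rho$.

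Choose a nondegenerate subspace $\mathbb X_1\subseteq\mathbb X$ of dimension $\rho$. Choose also $\mathbb Y_1\subseteq\mathbb Y$ perfectly paired with the radical of $U$. Then $\mathbb V=\mathbb X_1\oplus U\oplus\mathbb Y_1$ is nondegenerate of dimension ten. By 4.1, $U$ has a complement $\mathbb L$ in $\mathbb V$ on which $q$ vanishes.

Choose coordinates $(a,b,z)$ on $\hat T[[v]]$ over $B$ such that $\mathbb V=\{z=0\}$, $q|_{\mathbb V}=\sum a_ib_i$ and $\mathbb L=\{z=a=0\}$. Apply 4.2 to $\tilde{\mathcal K}$ with $O=B[[z]]$, and then set $v=0$. This gives
$$\mathcal K\cong\{a;b\}\otimes K'$$
over $\hat T$. Since $\mathbb L\cap U=0$, we have $\hat T=S[[a]]$. Let $\phi\colon\hat T\to\hat T/(a)=S$ be the quotient map, and put $c=\phi(\lambda)$.

*Step 4: the factor $K'$ is trivial.* The factorisation $F=\phi^*N'\otimes\phi^*K'$ of $f$ is minimal. By 2.2,
$$\mathcal Hom(\mathcal N,\mathcal K)\simeq\mathcal Hom(N\otimes\phi^*N'^\vee,\phi^*K')=\mathcal Hom(N,F),$$
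compatibly with the bimodule structures and with reduction. Thus $\xi$ becomes a map $N\to F$. By 3.2 and 2.1 its reduction is a homotopy equivalence, so $\xi$ is an isomorphism.

Hence $\operatorname{rk}N=\operatorname{rk}N'\cdot\operatorname{rk}K'$, and so $\operatorname{rk}K'=1$. In particular $K'$ has zero differential, and $f=c\,\phi(f')$.

It remains to arrange that $K'$ is even. Its parity is determined by that of the line in the Clifford module $\tilde{\mathcal K}\otimes k$ which is annihilated by $\mathbb L$. As $f'_0$ has order two, there is some $e\in U$ with $q(e)\ne0$. The reflection $s_e$ of $\mathbb V$ preserves $U$, so $s_e\mathbb L$ is another permitted choice of $\mathbb L$. Clifford multiplication by $e$ is odd, and it carries the line annihilated by $\mathbb L$ to the line annihilated by $s_e\mathbb L$. So for one of the two choices, $F=\phi^*N'$. The formula for $\sigma$ is then (3.A).

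*Step 5: $\phi\colon S'\to S$ is an isomorphism.* At any prime of $S_0$ containing the $\phi(x_i')$, the factorisation $N_0\cong\phi^*N_0'$ is minimal. So that prime lies in the support of $\Lambda_0$, and is maximal. Hence $S_0$ is finite over $S_0'$. Both rings are regular, so $S_0$ is free over $S'_0$.

Now $\Lambda_0\cong\Lambda_0'\otimes_{S'_0}S_0$, and $\dim\Lambda_0=\dim\Lambda'_0$, so the rank is one. Thus $\phi_0$ is an isomorphism, and therefore so is $\phi$. ∎

## 5. Flops

This section shows that a flop of any dimension gives a triple, and that the base of the triple can be seen in the contraction algebra.

### 5.1. Notation and slicing

**Setup 5.1.** Let $(R,\mathfrak m)$ be a complete local $k$-algebra with residue field $k$, of dimension $d\ge3$. Assume that $R$ is *compound Du Val*: there is a regular sequence $z_1,\dots,z_{d-2}$ for which $R_1=R/(z)$ is a rational double point.

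A *smooth flopping contraction* is a projective birational morphism $\pi\colon X\to\operatorname{Spec}R$ such that $X$ is regular, $\pi$ is an isomorphism in codimension one, and the closed fibre $C$ has dimension one.

Then $R=S/(f)$ is a normal hypersurface of multiplicity two, and $\omega_X\cong\mathcal O_X$. The map $\pi$ is an isomorphism precisely over the regular locus, so $\operatorname{Sing}R$ has dimension at most $d-3$.

Call $t=(t_1,\dots,t_{d-3})$ in $\mathfrak m$ a *slice* if $X_0=V(t)\subset X$ is regular of dimension three, and $R_0=R/(t)$ is an isolated hypersurface singularity of multiplicity two. Given a slice, put $B=k[[t]]$ and write $S=B[[x_1,\dots,x_4]]$.

**Lemma 5.2.** *We have $\mathrm H^1(\mathcal O_X)=0$. Moreover $t$ is a slice whenever its linear part lies in a certain dense open subset of $(\mathfrak m/\mathfrak m^2)^{d-3}$.*

*Proof.* Put $X_1=V(z)\subset X$. The ring $R$ is regular at every non-closed point of $V(z)$, so $X_1\to\operatorname{Spec}R_1$ is an isomorphism away from $C$. Thus $X_1$ is an integral Gorenstein surface, and a generator of $\omega_{R_1}$ generates $\omega_{X_1}$.

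As $R_1$ is rational, this generator is regular on a resolution $g\colon Y\to X_1$. So $g_*\omega_Y=\omega_{X_1}$, and $X_1$ is normal with at worst rational double points. In particular $\mathrm H^1(\mathcal O_{X_1})=0$, and Nakayama's lemma gives $\mathrm H^1(\mathcal O_X)=0$.

For a closed point $p\in C$, consider the map $\langle z_1,\dots,z_{d-2}\rangle\to\mathfrak m_p/\mathfrak m_p^2$. It is injective unless $p$ is one of the finitely many singular points of $X_1$, where its kernel is a line. A basis $t$ of a hyperplane avoiding these lines makes $V(t)$ regular. Regularity of $V(t)$ is an open condition on the linear part of $t$, since $C$ is proper. Finally, general linear forms cut $\operatorname{Sing}R$ down to the closed point, and preserve the multiplicity. ∎

By Van den Bergh [VdB, §§3.2, 3.5], $X$ carries a canonical basic tilting bundle $\mathcal V=\mathcal O_X\oplus\mathcal M$, with $\det\mathcal M$ ample. Writing $N=\mathrm H^0(\mathcal M)$, the algebra $\mathrm A=\operatorname{End}_X(\mathcal V)=\operatorname{End}_R(R\oplus N)$ is maximal Cohen–Macaulay over $R$.

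The *contraction algebra* is $\mathrm A_{\rm con}=\underline{\operatorname{End}}_R(N)$. By [Eis] we may view $N$ as a minimal factorisation of $f$, and then $\mathrm A_{\rm con}=[N,N]^0=\Lambda$.

**Lemma 5.3.** *For any slice, $N_0$ is basic and cluster tilting, and $\Lambda_0$ is the contraction algebra of $X_0$.*

*Proof.* The sequence $t$ is regular on $\mathrm A$, so $\mathcal V|_{X_0}$ is tilting with endomorphism ring $\mathrm A_0$. Its summands remain indecomposable, with unchanged degrees on the curves, so it is Van den Bergh's bundle for $X_0$.

The algebra $\mathrm A_0=\operatorname{End}_{R_0}(R_0\oplus N_0)$ is Cohen–Macaulay, and has global dimension three since $X_0$ is regular. As $R_0$ is isolated, the depth lemma gives $\operatorname{Ext}^1(N_0,N_0)=0$. For a maximal Cohen–Macaulay module $F$, the $\mathrm A_0$-module $\operatorname{Hom}(R_0\oplus N_0,F)$ has depth at least two, and so projective dimension at most one. This gives the required two-term resolution of $F$. ∎

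### 5.2. The centre

Fix a slice. Let $\Omega$ be the sheaf of continuous differentials of $X$ over $B$, which is locally free of rank three since $X_0$ is regular. Let $\mathcal J\subseteq\mathcal O_X$ be the ideal generated by the four partial derivatives $\partial f/\partial x_i$.

**Lemma 5.4.** *There are exact sequences*
$$0\to\mathcal O_X\xrightarrow{df}\mathcal O_X^4\to\Omega\to\Omega_{X/R}\to0,\qquad 0\to\Omega^\vee\to\mathcal O_X^4\to\mathcal J\to0 .$$
*In particular, $\mathcal O_X/\mathcal J=\mathcal Ext^2(\Omega_{X/R},\mathcal O_X)$ is Cohen–Macaulay of codimension two.*

*Proof.* The map $\mathcal O_X^4\to\Omega$ degenerates in codimension at least two. By the Buchsbaum–Rim complex its kernel is a line bundle. The section $df$ generates that line bundle away from the exceptional locus, and hence everywhere. Dualising gives the remaining statements. ∎

**Proposition 5.5.** *The map $R_0\to Z(\Lambda_0)$ is surjective, with kernel $\mathrm H^0(X_0,\mathcal J_0)$. Consequently $S\to Z(\Lambda)$ is surjective, and the same holds for every triple, over any base, that reduces to $(S_0,f_0,N_0)$.*

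*Proof.* The second sentence follows from the first, by applying 2.3(1) to the complex $S\to\Lambda\to\operatorname{Hom}_B(\Lambda,\Lambda)$ given by commutators. So assume that $d=3$.

By tilting and [Kel, 5.2], the Hochschild homology of $\mathrm A$ over $k$ is the hypercohomology of the sheafified Hochschild complex of $X$. The homology sheaves of that complex are quasi-coherent, and begin with $\mathcal O_X$ and $\Omega_{X/k}$. Quasi-coherent sheaves on $X$ have no cohomology above degree one. So there is an exact sequence of $R$-modules
$$0\to\mathrm H^1(\Omega_{X/k})\to\mathrm A/[\mathrm A,\mathrm A]\to R\to0 .$$
It is split by the endomorphisms of the summand $\mathcal O_X$ of $\mathcal V$, and the cokernel of this splitting is $\Lambda/[\Lambda,\Lambda]$. Globally generated sheaves have no $\mathrm H^1$, so
$$\Lambda/[\Lambda,\Lambda]\cong\mathrm H^1(\Omega_{X/k})\cong\mathrm H^1(\Omega_{X/R}).$$

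The sheaf $\Omega_{X/R}$ is supported on $C$. Using in turn the symmetry of $\Lambda$, Grothendieck duality and 5.4, there are isomorphisms of $R$-modules
$$Z(\Lambda)\cong(\Lambda/[\Lambda,\Lambda])^*\cong\operatorname{Ext}^2_X(\Omega_{X/R},\mathcal O_X)\cong\mathrm H^0(\mathcal O_X/\mathcal J).$$
The last is $R/\mathrm H^0(\mathcal J)$, because $\mathcal J$ is globally generated. Thus $Z(\Lambda)$ is a cyclic $R$-module of finite length. Since $1\notin\mathfrak mZ(\Lambda)$, it is generated by $1$. ∎

**Corollary 5.6.**

1. *For any slice, $(S,f,N)$ is a triple over $B$ with algebra $\mathrm A_{\rm con}$.*
2. *Given two smooth flopping contractions and an isomorphism $Z(\Lambda')\cong Z(\Lambda)$, the dimensions are equal, and there are slices $t'$ and $t$ whose images in the centres correspond.*

*Proof.* (1) By 5.5 the centre of $\Lambda_0$ is local, so $\Lambda_0$ is connected. The rest is 5.3.

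(2) By (1), the centre has Krull dimension $d-3$. By 5.5, the vector space of pairs in $\mathfrak m\times\mathfrak m'$ with corresponding images surjects onto both $\mathfrak m/\mathfrak m^2$ and $\mathfrak m'/\mathfrak m'^2$. Choose a finite dimensional subspace that still surjects onto both. By 5.2, any $d-3$ general elements of it give slices on both sides. ∎

## 6. Donovan–Wemyss in every dimension

Let $X\to\operatorname{Spec}R$ and $X'\to\operatorname{Spec}R'$ be as in 5.1, with contraction algebras $\Lambda$ and $\Lambda'$.

**Theorem 6.1.** *Every isomorphism $\sigma\colon\Lambda'\to\Lambda$ is induced by isomorphisms $g\colon X\to X'$ and $\mathcal M\cong g^*\mathcal M'$. In particular, $X\cong X'$ if and only if $\Lambda\cong\Lambda'$.*

*Proof.* Choose slices as in 5.6(2). Then $\sigma$ is a $B$-algebra isomorphism between the algebras of two triples. By 4.3 it is induced by an isomorphism $R'\cong R$ and a compatible isomorphism $N\cong N'$.

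Let $U\subset\operatorname{Spec}R$ be the regular locus. Since $\pi$ is small and $\det\mathcal M$ is ample,
$$X=\operatorname{Proj}\bigoplus_{n\ge0}\mathrm H^0\big(U,(\det N|_U)^{\otimes n}\big),$$
and likewise for $X'$. This gives $g$. The bundles $\mathcal M$ and $g^*\mathcal M'$ agree outside codimension two, so they agree. The converse holds because $R=\mathrm H^0(\mathcal O_X)$ and $\mathcal V$ are determined by $X$. ∎

**Theorem 6.2.** *$R\cong R'$ if and only if $\mathrm D^{\rm b}(\operatorname{mod}\Lambda)\simeq\mathrm D^{\rm b}(\operatorname{mod}\Lambda')$.*

*Proof.* We use two standard facts about $\mathcal C$ [ZZ]. All basic cluster tilting objects have the same number of summands, and a basic rigid object with that many summands is cluster tilting.

Let $Q$ be a bounded complex of projective $\Lambda$-modules with a lift $\tilde Q$, and put $N_Q=\tilde Q\otimes_\Gamma N$. Filtering by the terms of $Q$ gives a multiplicative spectral sequence, concentrated in even rows $q$, where
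$$E_2^{p,q}=\operatorname{Hom}(Q,Q[p])\ \Longrightarrow\ [N_Q,N_Q]^{p+q}.\tag{6.A}$$

($\Leftarrow$) By Rickard [Ric], there is a tilting complex $Q$ with $\operatorname{End}(Q)\cong\Lambda'$, and the natural map $Z(\Lambda)\to Z(\Lambda')$ is an isomorphism. Choose slices as in 5.6(2), so that $\operatorname{End}(Q)\cong\Lambda'$ is $B$-linear.

By 2.5 the complex $Q$ lifts. By (6.A), $N_Q$ is rigid with endomorphism algebra $\Lambda'$. This is free over $B$, so the reduction of $N_Q$ is rigid with endomorphism algebra $\Lambda'_0$. Derived equivalent algebras have the same number of simples, so that reduction is cluster tilting. Thus the minimal model of $N_Q$ gives a triple $(S,f,N_Q)$ with algebra $\Lambda'$, and 4.3 shows that $R\cong R'$.

($\Rightarrow$) Identify $R=R'$, and choose a common slice. The object $N_0'$ is the cone of a map in $\operatorname{add}N_0$. Lift that map to $\operatorname{add}N$, and let $Q$ be the corresponding two-term complex of projectives. By 2.3(2), the homotopy equivalence between the reductions of $N_Q$ and $N'$ lifts, so $N_Q\simeq N'$.

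The spectral sequence (6.A) now has three columns, and degenerates. Hence $\operatorname{Hom}(Q,Q[\pm1])=0$ and $\operatorname{End}(Q)\cong\Lambda'$. So $Q$ is a two-term presilting complex with as many indecomposable summands as $\Lambda$. By [AI, 2.27] it equals its Bongartz completion, and is therefore a tilting complex. ∎

## 7. Stable equivalences

**Setup 7.1.** Let $k=\mathbb C$. Let $X_0\to\operatorname{Spec}R_0$ and $X_0'\to\operatorname{Spec}R'_0$ be smooth $3$-fold flopping contractions, each with one curve. Their contraction algebras $\Lambda_0$ and $\Lambda_0'$ are local and symmetric.

Suppose that a $\Lambda_0'$-$\Lambda_0$-bimodule $M_0$ induces a *stable equivalence of Morita type*. This means that $M_0$ is finitely generated projective on each side, and that there is a $\Lambda_0$-$\Lambda_0'$-bimodule of the same kind which is inverse to it up to projective bimodule summands.

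Tensoring with $M_0$ gives equivalences between the stable categories of bimodules that are projective on each side. Hence the natural maps
$$\mathrm{HH}^2(\Lambda_0')\to\operatorname{Ext}^2(M_0,M_0)\leftarrow\mathrm{HH}^2(\Lambda_0)\tag{7.A}$$
are bijective. The adjunction units $\Lambda_0\to\operatorname{End}_{\Lambda'_0}(M_0)$ and $\Lambda_0'\to\operatorname{End}_{\Lambda_0}(M_0)$ are injective stable isomorphisms, so their cokernels are projective bimodules. Also $\dim\Lambda_0=\dim\Lambda'_0$, since this number is the order of the Grothendieck group of the stable module category.

Write $I\subset S_0$ for the annihilator of $\Lambda_0$. By 5.5, $S_0/I=Z(\Lambda_0)$, and then 3.4 gives
$$\dim I/J=\dim\mathrm{HH}^2(\Lambda_0).\tag{7.B}$$

### 7.1. Deforming the equivalence

**Lemma 7.2.** *Let $B_1\to B_2$ be a surjection of artinian local $\mathbb C$-algebras, with one-dimensional kernel $(\epsilon)$. Any triple over $B_2$ that reduces to $(S_0,f_0,N_0)$ lifts to $B_1$. Moreover, every flat lift of its algebra comes from a lift of the triple.*

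*Proof.* Choose arbitrary lifts $f$ and $\delta$. Then $\delta^2=f+\epsilon o$, where $o$ is a closed endomorphism of $N_0$. By 2.3(2), each element of $\Lambda_0$ is represented by an endomorphism that is closed over $B_2$. If $\alpha$ is a lift of it to $B_1$, and $[\delta,\alpha]=\epsilon\eta$, then $[o,\alpha_0]=[\delta_0,\eta]$.

So the class of $o$ is central. By 5.5, $o=g-[\delta_0,h]$ for some $g\in S_0$, and then $(\delta+\epsilon h)^2=f+\epsilon g$. This is the required lift.

The lifts form a torsor under the space of pairs $(g,h)$ with $g=[\delta_0,h]$, in which $g$ ranges over $I$. Passing to algebras is equivariant for the Kodaira–Spencer map from this space to $\mathrm{HH}^2(\Lambda_0)$. It suffices to show that this map is surjective.

Suppose that $(g,h)$ lies in its kernel. By 4.3, applied over $\mathbb C[\epsilon]/(\epsilon^2)$, the first order deformation $f_0+\epsilon g$ of $R_0$ is trivial. So $g\in J$. Thus the map has rank at least $\dim I/J$, and it is surjective by (7.B). ∎

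**Lemma 7.3.** *Let $B$ be a power series ring over $\mathbb C$, and $(S,f,N)$ a triple over $B$ reducing to that of $X_0$. Then there exist a triple $(S',f',N')$ over $B$ reducing to that of $X'_0$, and a $\Lambda'$-$\Lambda$-bimodule $M$, free on each side, such that for some $p,p'\geq0$*
$$\operatorname{End}_{\Lambda'}(M)\cong\Lambda\oplus(\Lambda\otimes_B\Lambda)^{p},\qquad\operatorname{End}_{\Lambda}(M)\cong\Lambda'\oplus(\Lambda'\otimes_B\Lambda')^{p'}$$
*as bimodules.*

*Proof.* We construct the primed triple and a flat lift $M$ of $M_0$ over successive artinian quotients of $B$. At each step, first lift the primed triple using 7.2. The obstruction to lifting $M$ lies in $\operatorname{Ext}^2(M_0,M_0)$. Changing the lift of $\Lambda'$ by a class in $\mathrm{HH}^2(\Lambda'_0)$ changes the obstruction by the image of that class under (7.A). So by 7.2 some lift of the triple makes the obstruction vanish.

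In the limit, $M$ is free on each side because $M_0$ is. The two units are injective modulo $\mathfrak b$, so their cokernels are $B$-flat with projective reductions. Hence the cokernels are projective bimodules, and these are free since the algebras are local. ∎

We apply this to a generic deformation of $X_0$. By [KM] (see also [BKL, §2]), $X_0\to\operatorname{Spec}R_0$ is the completed pullback, along a formal arc $\nu(t)$, of a flat family of surface contractions. The base of this family is $\mathfrak h/\mathsf W\cong\mathbb A^r$, where $\mathfrak h$ is an ADE Cartan subalgebra and $\mathsf W$ is a parabolic subgroup of its Weyl group. Above $h\in\mathfrak h$ lies a crepant partial resolution of a surface whose Du Val singularities are given by the roots vanishing on $h$.

Put $B=\mathbb C[[s_1,\dots,s_r]]$, and let $\mathbb K$ be an algebraic closure of its fraction field. Pulling back along $\nu(t)+s$ gives a smooth flopping contraction $X\to\operatorname{Spec}R$, in which $s$ is a slice with fibre $X_0$. It has two properties.

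**(G1)** A generic translate of the arc is transverse to the discriminant. So over $\mathbb K$ the exceptional locus consists of disjoint $(-1,-1)$-curves, contracted to nodes. Of these, $n_j$ have $j$ times the class of the original curve, where $n_1,\dots,n_\ell\geq1$ are the Gopakumar–Vafa invariants and $\ell$ is the length [BKL]. Correspondingly $\Lambda_{\mathbb K}\cong\prod_jM_j(\mathbb K)^{n_j}$; see [HT, §4] and [KP].

**(G2)** The sheaf $\Omega_{X/R}$ is locally cyclic outside a closed subset of codimension at least four in $X$.

To see (G2), stratify $\mathfrak h$ by the rank of the system of vanishing roots, which is the codimension of the stratum. In rank at most two the surface singularities have type $A$, so the fibres are reduced chains of lines. These are smooth in rank one, and have finitely many singular points in rank two. In rank at least three, the exceptional curves already sweep out a locus of codimension at least four.

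From now on, $(S,f,N)$ is the triple of this $X$, and $(S',f',N')$ and $M$ are given by 7.3.

### 7.2. Matching the centres

**Lemma 7.4.** *Let $\mathbf d,\mathbf d'\in\mathbb Z^n$ have positive entries. Suppose that each of $1,\dots,\max\mathbf d$ occurs in $\mathbf d$, and that $1$ occurs at least five times. Then every isometry $\mu$ from the lattice $L=\mathbf d^\perp$ to the lattice $L'=\mathbf d'^\perp$ is the restriction of a signed permutation matrix.*

*Proof.* Number the coordinates so that $\mathbf d_1=\dots=\mathbf d_5=1$. By positivity, every vector in $L'$ of squared length two has the form $e_b-e_{b'}$. The four vectors $\mu(e_1-e_i)$, for $2\le i\le5$, have pairwise inner product one. So they all have the same positive index, or all have the same negative index. After renumbering the target and possibly replacing $\mu$ by $-\mu$, we may assume that $\mu$ fixes $e_i-e_j$ for all $i,j\le5$.

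Pairing with these vectors shows that $\varepsilon(v)=(\mu v)_i-v_i$ is independent of $i\le5$. The lattice $L$ is generated by the vectors $e_a-e_{a'}$ with $\mathbf d_a=\mathbf d_{a'}$, together with the vectors $e_1+e_a-e_{a'}$ with $a\neq1$ and $\mathbf d_{a'}=\mathbf d_a+1$. Each such generator $v$ has squared length at most three, and at least three of $v_1,\dots,v_5$ vanish.

If $\varepsilon(v)\ne0$, then $\mu v$ has three equal non-zero coordinates, and so no others. This contradicts $\mu v\perp\mathbf d'$. Hence $\varepsilon=0$. Now $\mathbb Z^n=L\oplus\mathbb Ze_1$, and extending $\mu$ by $e_1\mapsto e_1$ gives an isometry of $\mathbb Z^n$. ∎

**Proposition 7.5.** *We have $\dim Z(\Lambda_0)=\dim Z(\Lambda'_0)=\sum n_j$. If $n_1\ge5$, then $Z(\Lambda)\cong Z(\Lambda')$ as $B$-algebras.*

*Proof.* By 5.5, every central element of $\Lambda_0$ lifts to the centre of $\Lambda$. The commutator map is split injective on a complement to a set of such lifts. Hence $Z(\Lambda)$ is free over $B$ with reduction $Z(\Lambda_0)$, and the same is true for $\Lambda'$.

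The bimodule $M^\vee=\operatorname{Hom}_\Lambda(M,\Lambda)$ reduces to $M_0^*$, so it is free on each side. By 7.3, $\Lambda'$ is a summand of $M\otimes_\Lambda M^\vee$. As $\Lambda_{\mathbb K}$ is separable, over $\mathbb K$ the latter is a summand of the projective bimodule $M_{\mathbb K}\otimes_{\mathbb K}M^\vee_{\mathbb K}$. Thus $\Lambda'_{\mathbb K}$ is semisimple.

Let $\mathbf d$ and $\mathbf d'$ be the column vectors of dimensions of the simple modules over $\Lambda_{\mathbb K}$ and $\Lambda'_{\mathbb K}$. Let $\mu$ be the matrix of multiplicities of the simple bimodules in $M_{\mathbb K}$. By 7.3,
$$\mu^{\mathsf T}\mu=1+p\,\mathbf d\mathbf d^{\mathsf T},\qquad\mu\mu^{\mathsf T}=1+p'\,\mathbf d'\mathbf d'^{\mathsf T},\qquad\mu\mathbf d\in\mathbb Z\mathbf d',\qquad\mu^{\mathsf T}\mathbf d'\in\mathbb Z\mathbf d .$$
So $\mu$ and $\mu^{\mathsf T}$ restrict to inverse isometries between $L=\mathbf d^\perp$ and $L'=\mathbf d'^\perp$. Comparing ranks proves the first statement.

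Now suppose that $n_1\ge5$. By 7.4 there is a signed permutation matrix $\theta$ that agrees with $\mu$ on $L$. Then $\theta-\mu$ kills $L$, and its transpose kills $L'$. So for some $c\in\mathbb Q$,
$$\theta=\mu+c\,\mathbf d'\mathbf d^{\mathsf T},\qquad\theta^{-1}=\mu^{\mathsf T}+c\,\mathbf d\mathbf d'^{\mathsf T}.$$

Let $\mathrm{Tr}=\operatorname{Hom}_B(\Lambda/[\Lambda,\Lambda],B)$, and define $\mathrm{Tr}'$ similarly. Over $\mathbb K$ these have bases given by the irreducible characters. A $\Lambda'$-$\Lambda$-bimodule that is free over $\Lambda$ gives a $B$-linear transfer $\mathrm{Tr}\to\mathrm{Tr}'$: one applies a trace function on $\Lambda$ to the traces of the matrices by which $\Lambda'$ acts.

In the character bases, the transfers of $M$ and $\Lambda'\otimes_B\Lambda$ are $\mu$ and $\mathbf d'\mathbf d^{\mathsf T}$. The transfers of $M^\vee$ and $\Lambda\otimes_B\Lambda'$ are their transposes. Therefore $\theta$ restricts to an isomorphism $\mathrm{Tr}\to\mathrm{Tr}'$. Being a signed permutation of the characters, it is linear over an algebra isomorphism $Z(\Lambda_{\mathbb K})\cong Z(\Lambda'_{\mathbb K})$.

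Finally, since $\Lambda_0$ is symmetric, $\Lambda/[\Lambda,\Lambda]$ is generated by $\dim Z(\Lambda_0)$ elements. This number is also its rank, so it is free. A symmetrising form on $\Lambda_0$ therefore lifts, and $\mathrm{Tr}$ is free of rank one over $Z(\Lambda)$. Hence $Z(\Lambda)$ is exactly the stabiliser of $\mathrm{Tr}$ in $Z(\Lambda_{\mathbb K})$. The same holds for $\Lambda'$, so the isomorphism carries $Z(\Lambda)$ onto $Z(\Lambda')$. ∎

### 7.3. Recovering the equation

**Lemma 7.6.**

1. *$I^2\subseteq(f_0)+IJ$.*
2. *If $g\in S$ and its four derivatives $\partial g/\partial x_i$ all annihilate $\Lambda$, then $g_0\in(f_0)+IJ$.*

*Proof.* (1) On $X_0$ there is an exact sequence
$$\textstyle\bigwedge^2\mathcal O^4\to\mathcal O^4\otimes\mathcal J_0\to\operatorname{Sym}^2\mathcal J_0\to0.$$
The image of the first map is globally generated, so it has no $\mathrm H^1$. Since $\mathrm H^0(\mathcal J_0)=IR_0$ by 5.5, the image of $\mathrm H^0(\operatorname{Sym}^2\mathcal J_0)\to R_0$ is $IJR_0$. That image contains $I^2R_0$.

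(2) By 5.4, each generic point of $V(\mathcal J)\subset X$ lies over the generic point of $\operatorname{Spec}B$, and so above one of the nodes in (G1). At such a node, both $g$ and its differential vanish, and the derivatives of $f$ generate the maximal ideal. So $g\in\mathcal J^2$ at each generic point of $V(\mathcal J)$.

By 5.4, $\mathcal J$ needs locally one more generator than $\Omega_{X/R}$. By (G2) it is therefore a local complete intersection on an open set $U$ whose complement has codimension at least four. On $U$, we have $\operatorname{Sym}^2\mathcal J=\mathcal J^2$, and $\mathcal O/\mathcal J^2$ has no embedded points. Thus $g$ is a section of $\operatorname{Sym}^2\mathcal J$ over $U$.

The complex
$$0\to\textstyle\bigwedge^2\Omega^\vee\to\Omega^\vee\otimes\mathcal O^4\to\operatorname{Sym}^2\mathcal O^4\to\operatorname{Sym}^2\mathcal J\to0$$
is exact on $U$, and hence everywhere by the Peskine–Szpiro acyclicity lemma. So $\operatorname{Sym}^2\mathcal J$ has depth at least two at every point outside $U$, and the section $g$ extends to $X$. Restricting to $X_0$, the proof of (1) gives $g_0\in(f_0)+IJ$. ∎

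**Theorem 7.7.** *Under Setup 7.1, $R_0\cong R'_0$. Consequently $\Lambda_0\cong\Lambda_0'$ and $X_0\cong X_0'$.*

*Proof.* Suppose first that $n_1\le4$ for both flops. Every flop of length at least three has $n_1\ge6$ [KP, Proposition E], so both lengths are at most two. The numbers $\dim\Lambda_0=n_1+4n_2$ and $\dim Z(\Lambda_0)=n_1+n_2$ are the same for the two flops, by 7.1 and 7.5. So their Gopakumar–Vafa invariants agree.

A flop of length one is determined by $n_1$ [Reid]. A flop of length two has $n_1\ge4$, and for each $n_2$ there is exactly one base singularity with invariants $(4,n_2)$ [BW1, §1.5]. Hence $R_0\cong R'_0$.

Otherwise, after swapping the flops, we may assume that $n_1\ge5$. By 7.5, $Z(\Lambda)\cong Z(\Lambda')$. By 5.5 this lifts to a $B$-algebra isomorphism $S\cong S'$, and we use it to identify the two rings. Then $\Lambda$ and $\Lambda'$ have the same annihilator. The element $f'$ and its derivatives are null-homotopic on $N'$, so 7.6(2) gives
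$$f_0'\in\mathbb I:=(f_0)+IJ .$$

By 7.6(1) and Taylor's formula, $(1+a)f_0(x+i)$ lies in $\mathbb I$ for all $a\in S_0$ and $i\in I^{\oplus4}$. Work modulo a high power of the maximal ideal $\mathfrak n$ of $S_0$. The differential at the origin of the map $(a,i)\mapsto(1+a)f_0(x+i)$ has image $\mathbb I$, so the map is dominant. Hence the jet of $f_0'$ lies in the closure of the contact orbit of the jet of $f_0$.

That orbit has codimension $\dim\mathfrak n/((f_0)+\mathfrak nJ)=\dim S_0/J+3$ in the jets of $\mathfrak n$. By (7.B),
$$\dim S_0/J=\dim Z(\Lambda_0)+\dim\mathrm{HH}^2(\Lambda_0),$$
which by 7.5 and (7.A) is the same for both flops. So the two orbits have equal dimension. As one lies in the closure of the other, they coincide. Finite determinacy [GLS, §I.2] now gives $R_0\cong R'_0$.

By 6.2 the contraction algebras are derived equivalent. Derived equivalent local algebras are isomorphic, and 6.1 then gives $X_0\cong X'_0$. This last paragraph also proves the easy direction of 1.3. ∎

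**Remark 7.8.** The number five in 7.4 cannot be lowered. For $\mathbf d=(1,1,1,1,2)$, the map
$$v\mapsto(v_1+v_5,\dots,v_4+v_5,-v_5)$$
is an isometry of $\mathbf d^\perp$ which is not the restriction of a signed permutation. This is why the flops with small $n_1$ are treated separately. To extend 7.7 to several curves by the present method, one would need to classify the analogous exceptional isometries, and we have not done so.

## References

[AI] T. Aihara and O. Iyama, *Silting mutation in triangulated categories*, J. Lond. Math. Soc. 85 (2012).

[Aug] J. August, *On the finiteness of the derived equivalence classes of some stable endomorphism rings*, Math. Z. 296 (2020).

[Boo] M. Booth, *On the classification of threefold flops*, arXiv:2610.24864.

[Bro] M. Broué, *Isométries parfaites, types de blocs, catégories dérivées*, Astérisque 181–182 (1990).

[BW1] G. Brown and M. Wemyss, *Local normal forms of noncommutative functions*, arXiv:2111.05900.

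[BW2] G. Brown and M. Wemyss, *The classification of smooth 3-fold flops*, arXiv:2610.31073.

[BKL] J. Bryan, S. Katz and N. C. Leung, *Multiple covers and the integrality conjecture for rational curves in Calabi–Yau threefolds*, J. Algebraic Geom. 10 (2001).

[dJvS] T. de Jong and D. van Straten, *Deformations of the normalization of hypersurfaces*, Math. Ann. 288 (1990).

[Don] W. Donovan, *Applications of noncommutative deformations*, arXiv:1703.03243.

[DW1] W. Donovan and M. Wemyss, *Noncommutative deformations and flops*, Duke Math. J. 165 (2016).

[DW2] W. Donovan and M. Wemyss, *Contractions and deformations*, Amer. J. Math. 141 (2019).

[Dyc] T. Dyckerhoff, *Compact generators in categories of matrix factorizations*, Duke Math. J. 159 (2011).

[Eis] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).

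[GLS] G.-M. Greuel, C. Lossen and E. Shustin, *Introduction to singularities and deformations*, Springer, 2007.

[HK] Z. Hua and B. Keller, *Cluster categories and rational curves*, Geom. Topol. 28 (2024).

[HT] Z. Hua and Y. Toda, *Contraction algebra and invariants of singularities*, arXiv:1601.04881.

[JKM] G. Jasso, B. Keller and F. Muro, *The Donovan–Wemyss conjecture via the derived Auslander–Iyama correspondence*, arXiv:2301.11593.

[KLW] J. Karmazyn, E. Lepri and M. Wemyss, *Trivial extension DG-algebras, unitally positive $A_\infty$-algebras, and applications*, arXiv:2411.17359.

[KP] J. Karmazyn and S. Pan, *Centres and semisimple deformations of contraction algebras*, arXiv:2611.09220.

[KM] S. Katz and D. R. Morrison, *Gorenstein threefold singularities with small resolutions via invariant theory for Weyl groups*, J. Algebraic Geom. 1 (1992).

[Kel] B. Keller, *On the cyclic homology of ringed spaces and schemes*, Doc. Math. 3 (1998).

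[KR] B. Keller and I. Reiten, *Cluster-tilted algebras are Gorenstein and stably Calabi–Yau*, Adv. Math. 211 (2007).

[KL] R. Kessar and M. Linckelmann, *On stable equivalences and blocks with one simple module*, J. Algebra 323 (2010).

[Knö] H. Knörrer, *Cohen–Macaulay modules on hypersurface singularities I*, Invent. Math. 88 (1987).

[Reid] M. Reid, *Minimal models of canonical 3-folds*, Adv. Stud. Pure Math. 1 (1983).

[Ric] J. Rickard, *Morita theory for derived categories*, J. London Math. Soc. 39 (1989).

[VdB] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).

[ZZ] Y. Zhou and B. Zhu, *Maximal rigid subcategories in 2-Calabi–Yau triangulated categories*, J. Algebra 348 (2011).
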